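\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newcommand{\indepe}{\mathop{\perp\!\!\!\perp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KS}{\mathrm{KS}}
\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Assumption}{Assumption}
\newtheorem{Example}{Example}
\newtheorem{Remark}{Remark}

\begin{document}

\title{Point Identification of Nonseparable Models using Binary Instruments without a First Stage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask what a binary instrument reveals about a nonseparable model with $d$ continuous endogenous variables when no equation is specified for those variables.
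Let the structural function be invertible in the unobservable and have smoothness $r$.
Let the joint density of the endogenous variables and the unobservable have smoothness $s\geq d$ in the unobservable.
If $r<s+1$, the model is never point identified.
If $r>s+1$, all individual counterfactuals are point identified for almost every joint density.
This holds for scalar and vector responses, and for any given distributions of the endogenous variables in the two instrument groups.
It requires no control variable, no intersection of distribution functions, and no monotonicity or concavity in the explanatory variables.
We also give an estimator and a finite-sample confidence set that converge, for almost every density, at a polynomial rate approaching $n^{-1/2}$ as $r$ grows.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper is concerned with the single structural equation
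\begin{equation}\label{model}
Y=g(X,\epsilon),\qquad Z\indepe\epsilon .
\end{equation}
Here $X\in\R^d$ is continuous and endogenous, the instrument $Z$ takes the values $0$ and $1$, and the response $Y$ and the unobservable $\epsilon$ take values in $\R^m$.
The function $g(x,\cdot)$ is invertible, which in the leading case $m=1$ means strictly monotone.
There is no second equation, so $X$ may depend on $Z$, $\epsilon$, and any number of other unobservables.
The object of interest is the counterfactual map
$$
T_{x',x}(y)\equiv g\left(x',g^{-1}(x,y)\right),
$$
which gives the response at $x'$ of a unit observed at $(x,y)$.

D'Haultf\oe uille and F\'evrier (2015) and Torgovitsky (2015) discovered that a binary instrument can identify this map.
They add a first stage $X=h(Z,\eta)$ that is strictly increasing in a scalar $\eta$, and they require the distribution functions of $X$ given $Z=0$ and $Z=1$ to intersect.
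Ishihara (2021) observes that the intersection is absent when the instrument moves everyone in the same direction, as a cash transfer does.
Keeping the first stage, he obtains bounds when $g$ is monotone or concave in $x$, and point identification when $g$ is also flat or linear on a long enough interval.
The first stage is itself restrictive.
It says that the instrument leaves every unit's rank in the distribution of $X$ unchanged, and control variables generally fail to exist under richer heterogeneity (Kasy, 2011).

Without a first stage, identification appears to be ruled out by counting.
If $m=1$ and $\epsilon$ is uniform, model (\ref{model}) says that $P(Y\leq g(X,e)\mid Z=z)=e$ for $z=0,1$.
For each $e$, these are two equations for the unknown function $g(\cdot,e)$.
For this reason, the results of Chernozhukov and Hansen (2005) and Chernozhukov, Imbens, and Newey (2007) use completeness conditions that a binary instrument cannot satisfy when $X$ is continuous.

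We show that this count is misleading, and we locate the exact boundary of identification.
Suppose that $g$ is known to have H\"older smoothness $r$, and that the density of $(X,\epsilon)$ given $Z$ has smoothness $s\geq d$ in $\epsilon$.
If $r<s+1$, no density yields point identification (Theorem \ref{thm:non}).
If $r>s+1$, almost every density yields global point identification, for all $g$ at once (Theorem \ref{thm:id}).
The threshold depends on neither $d$ nor $m$.
``Almost every'' holds in both the measure-theoretic and the topological sense, with the distributions of $X$ given $Z$ held fixed.
In particular, those distributions need not intersect.
The proof is quantitative, and it yields an estimator that converges uniformly at rate $n^{-1/2+O(1/r)}$ (Theorem \ref{thm:est}).

These are statements about almost every density, and there are exceptions.
The linear first stage that motivates Ishihara (2021) is one of them.
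For finite $r$, so is every infinitely differentiable density.
We therefore also give a confidence set that is valid whether or not the model is identified.

The closest earlier results concern the additive model $Y=g(X)+U$ with $U\indepe Z$.
Dunker et al.\ (2014) and Centorrino, F\`eve, and Florens (2025) study its local identification and estimation with discrete instruments.
Loh (2019) proves global identification on a topologically generic set of densities.
In the additive model, all quantiles share one unknown function of $x$, so the count above is no obstacle.
In model (\ref{model}), every quantile has its own function of $x$.
The point identification results that we know for nonseparable models with continuous $X$ and binary $Z$ all add further structure.
Gunsilius (2023) and Holovchak et al.\ (2025) use multivariate monotone first stages.
Chernozhukov et al.\ (2024) restrict the copula of the unobservables.
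Caetano and Escanciano (2021) use variation of the first stage across an observed covariate.
In our argument, $\epsilon$ itself plays the part of that covariate.

Several of our tools have precedents.
Our notion of ``almost every'' is that of Hunt, Sauer, and Yorke (1992).
Andrews (2017) and Chen et al.\ (2014) use related notions to justify completeness and rank conditions.
Combining a random perturbation with a covering argument to obtain a H\"older continuous inverse is standard in embedding theory (Hunt and Kaloshin, 1999).
That roughness can reveal a smooth deformation, or restore uniqueness, is seen in other settings in Anderes and Chatterjee (2009) and Galeati and Gubinelli (2020).
The proof of Theorem \ref{thm:non} adapts the perturbation method of Dacorogna and Moser (1990).

Section 2 states the assumptions.
Section 3 explains the approach and proves that identification fails below the threshold.
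Section 4 establishes identification above it.
Section 5 treats estimation, and Section 6 concludes.
The proofs are collected in the Appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Model}

Let $\X=[0,1]^d$ and $\E=[0,1]^m$.
For $a>0$, write $a=k+a'$ with $k$ an integer and $a'\in(0,1]$.
Then $C^a$ denotes the functions whose derivatives up to order $k$ are bounded and whose $k$-th derivatives are H\"older continuous with exponent $a'$.
The norm $\|\cdot\|_{C^a}$ is the largest of these bounds and H\"older constants.
Inequalities between vectors are coordinatewise.
We fix $r>1$ and $s\geq d$.

\begin{Assumption}
We have $Z\indepe\epsilon$ and $0<P(Z=1)<1$.
\end{Assumption}

\begin{Assumption}
The function $g$ belongs to $\G^r$, the set of $C^r$ maps $\X\times\E\to\R^m$ such that, for each $x$, $g(x,\cdot)$ is injective and has an invertible Jacobian matrix everywhere.
\end{Assumption}

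Assumption 2 does not restrict the shape of $g$ in $x$.
When $m\geq2$, it does not require $g(x,\cdot)$ to be triangular or to be a gradient.

To allow the instrument to shift the support of $X$, fix closed rectangles $\X_0,\X_1\subset\X$ with nonempty interiors.
We assume that their interiors relative to $\X$ cover $\X$; the case $\X_0=\X_1=\X$ is included.
For a function $u$ on $\X\times\E$, put
$$
\|u\|_{(s)}\equiv\int_{\X}\|u(x,\cdot)\|_{C^s}\,dx .
$$

\begin{Assumption}
Given $Z=z$, the vector $(X,\epsilon)$ has a density $f_z$ that is continuous and positive on $\X_z\times\E$, vanishes elsewhere, and satisfies $\|f_z\|_{(s)}<\infty$.
\end{Assumption}

We call $f=(f_0,f_1)$ the \emph{design}.
The identified set is
$$
\G^r_I\equiv\left\{\tilde g\in\G^r:\ \tilde g(x,\E)=g(x,\E)\text{ for all }x,\ \text{ and }\ \tilde g^{-1}(X,Y)\indepe Z\right\}.
$$
The first condition says that $\tilde g$ reproduces the support of $Y$ given $X=x$.
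No normalization is placed on the distribution of $\tilde g^{-1}(X,Y)$.
Thus, without the instrument, every $\tilde g$ with the right range would fit the data.

We say that the model is \emph{point identified in $\G^r$} if every $\tilde g\in\G_I^r$ has the same counterfactual maps as $g$.
In that case, each unit's potential outcomes $g(x',\epsilon)=T_{x',X}(Y)$ are identified, and so is their joint distribution.
Under the usual normalization for $m=1$, in which $\epsilon$ is uniform and $g(x,\cdot)$ is increasing, $g(x,\cdot)$ is the quantile function of $T_{x,X}(Y)$.
Hence $g$ itself is then identified.

It remains to define ``almost every design.''
Let $\mathbb{F}$ be the Banach space of pairs $(u_0,u_1)$, with $u_z$ continuous on $\X_z\times\E$ and zero elsewhere, for which the norm $\sum_z(\sup|u_z|+\|u_z\|_{(s)})$ is finite.
Let $\mathbb{F}_0$ be the closed subspace on which $\int u_z\,dx\equiv0$ and $\int u_z\,de\equiv0$ for both $z$.
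Fix arbitrary positive continuous densities $f_{X|Z}(\cdot|z)$ on $\X_z$ and a positive $C^s$ density $f_\epsilon$ on $\E$.
Let $\F$ be the set of designs that satisfy Assumption 3 and have these marginals.
It is an open subset of a translate of $\mathbb{F}_0$, and it contains the product design.

A subset of $\F$ is \emph{shy} if it lies in a Borel set $S$ with the following property: there is a random element $\xi$ of $\mathbb{F}_0$, with compactly supported distribution, such that
$$
P(f+\xi\in S)=0\qquad\text{for every }f\in\mathbb{F}.
$$
A property holds for \emph{almost every design} if it fails only on a shy set.
In finite dimensions, shy sets are exactly the Lebesgue null sets.
In general, they have empty interior and are closed under countable unions (Hunt, Sauer, and Yorke, 1992).

\begin{Example}[Cash transfers with heterogeneous responses]\label{ex}
Let $X$ be household expenditure, $Y$ a scalar outcome, and $Z$ the control-group indicator of a cash transfer experiment, as in Ishihara (2021).
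Take $\X_1=[0,1-\zeta]$ and $\X_0=[\zeta,1]$ with $0<\zeta<1/2$, and suppose $F_{X|Z}(x|0)<F_{X|Z}(x|1)$ on $(0,1)$.
Consider the designs such that
\begin{equation}\label{mono}
F_{X|\epsilon,Z}(x|e,0)<F_{X|\epsilon,Z}(x|e,1)\qquad\text{for all }x\in(0,1),\ e\in[0,1].
\end{equation}
Each of them is generated by the potential expenditures $X(z)=Q_{X|\epsilon,Z}(V|\epsilon,z)$, where $Q$ denotes a conditional quantile function and $V$ is uniform and independent of $(\epsilon,Z)$.
The transfer then raises every household's expenditure, but it may reorder the households.
Condition (\ref{mono}) is automatic for $x\notin[\zeta,1-\zeta]$, and the product design satisfies it.
Hence these designs form a nonempty open subset of $\F$, and our results apply to almost all of them.
\end{Example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic idea of identification}

We first remove $g$ from the problem.
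Let $D\equiv f_1-f_0$.
By Assumption 1,
\begin{equation}\label{zero}
\int_\X D(x,e)\,dx=0\qquad\text{for all }e\in\E .
\end{equation}
A competitor $\tilde g$ has the residual $\tilde g^{-1}(X,Y)=H(X,\epsilon)$, where
\begin{equation}\label{H}
H(x,e)\equiv\tilde g^{-1}\left(x,g(x,e)\right).
\end{equation}
For $L\geq1$, let $\HH^r(L)$ be the set of maps $H:\X\times\E\to\E$ such that each $H(x,\cdot)$ is a bijection of $\E$, with inverse $\psi(x,\cdot)$, and $\|H\|_{C^r}\leq L$, $\|\psi\|_{C^r}\leq L$.
Let $\HH^r\equiv\bigcup_L\HH^r(L)$, and define
$$
\delta(H)\equiv\max_{i\leq d}\,\sup|\partial_{x_i}H|,\qquad
\KS_D(H)\equiv\sup_{t\in\R^m}\left|\iint D(x,e)\,1\{H(x,e)\leq t\}\,dx\,de\right|.
$$
The first quantity measures how wrong the competitor is.
The second is the Kolmogorov--Smirnov distance between the distributions of its residual in the two instrument groups.

\begin{Lemma}\label{lem:red}
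Under Assumptions 1--3, the model is point identified in $\G^r$ if and only if every $H\in\HH^r$ with $\KS_D(H)=0$ satisfies $\delta(H)=0$.
\end{Lemma}

The following heuristic explains the threshold.
On a window of width $\lambda$, the function $D(x,\cdot)$ typically departs from a polynomial by about $\lambda^s$.
By (\ref{zero}), these departures cancel when we integrate over $x$ with $\epsilon$ held fixed.
They have no reason to cancel when a false residual is held fixed instead.
A competitor can try to offset them through its Jacobian, but the Jacobian departs from a polynomial by only $\lambda^{r-1}$.
This is enough when $r\leq s+1$ and too little when $r>s+1$.

In the second case, some competitor might still achieve cancellation by coincidence.
However, at resolution $\lambda$ there are about $\lambda^{-m}$ windows, each giving one equation, whereas $\HH^r(L)$ has only about $\lambda^{-(d+m)/r}$ effective parameters.
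Once the quantiles are considered jointly, the equations outnumber the unknowns.

\subsection{Review of the triangular model}

Let $d=m=1$ and $X=h(Z,\eta)$, with $h$ strictly increasing in $\eta$ and $Z\indepe(\epsilon,\eta)$.
Put $\pi(x)=Q_{X|Z}(F_{X|Z}(x|0)|1)$.
Then $\epsilon$ has the same distribution given $(X,Z)=(x,0)$ as given $(X,Z)=(\pi(x),1)$.
A competing triangular model must share this property, which forces $H(\pi(x),\cdot)=H(x,\cdot)$.
D'Haultf\oe uille and F\'evrier (2015) and Torgovitsky (2015) iterate this identity toward an intersection of the two distribution functions and conclude that $H$ does not depend on $x$.
In the setting of Ishihara (2021), the iteration ends after finitely many steps, and shape restrictions are used to compare different orbits.

For instance, let $X=\eta+\zeta(1-Z)$ in Example \ref{ex}, and let
$$
H(x,e)=e+\tfrac12 e(1-e)\sin(2\pi x/\zeta).
$$
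Then $H(X,\epsilon)=H(\eta,\epsilon)$ is independent of $Z$, so no degree of smoothness identifies the model.
This failure comes from the rigidity of the first stage, which moves all units by the same amount.
Theorem \ref{thm:id} shows that arbitrarily small changes in the design remove it, with the distributions of $X$ given $Z$ unchanged.

\subsection{Unidentifiability under weak smoothness restrictions}

Below the threshold, identification fails for every design.

\begin{Theorem}\label{thm:non}
Suppose that Assumptions 1--3 hold and $r<s+1$.
Then the model is not point identified in $\G^r$.
The same is true for $r=s+1$, provided that $m=1$ or $s$ is not an integer.
\end{Theorem}

The proof begins with an arbitrary small distortion of $\epsilon$ that depends on $x$.
It then adds a second distortion that restores independence exactly.
The second distortion solves a divergence equation, so it is one derivative smoother than $D$.

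%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Identification under additional smoothness restrictions}

Section 4.1 bounds $\KS_D(H)$ from below by a power of $\delta(H)$ for a randomly perturbed $D$.
Section 4.2 deduces point identification, and Section 4.3 treats smoother designs.

\subsection{A stability inequality}

Fix $r>2$ and $L\geq1$.
Choose a $C^\infty$ function $\varphi$, supported in the open unit ball of $\R^m$, such that $\varphi(t)=|t|^2/2$ for $|t|\leq1/2$ and $\varphi$ is orthogonal to all polynomials of degree at most $r(s+m)$.
This is possible because the moments of $\varphi$ can be adjusted freely on the set $1/2<|t|<1$.
Choose $A\geq1$ such that every $H\in\HH^r(L)$ maps every cube of side $\lambda$ in $\X\times\E$ to a set of diameter at most $A\lambda/2$.

At level $j$, put $\lambda=2^{-j}$.
Call $t$ \emph{admissible} if the ball of radius $A\lambda$ around $t$ lies in $\E$.
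For such $t$, define the local moment
$$
\Lambda_{j,t}(D,H)\equiv\iint D(x,e)\,\varphi\!\left(\frac{H(x,e)-t}{A\lambda}\right)dx\,de .
$$
Every smooth compactly supported $\phi$ satisfies $\phi(y)=(-1)^m\int 1\{y\leq t\}\,\partial_1\cdots\partial_m\phi(t)\,dt$.
The $L^1$ norm of $\partial_1\cdots\partial_m\phi$ is unchanged when $\phi$ is translated or dilated.
Hence
\begin{equation}\label{KS}
|\Lambda_{j,t}(D,H)|\leq C\,\KS_D(H).
\end{equation}
Here and below, $C$ and $c$ denote positive constants that may depend on $r,s,d,m,L$ but not on $j$, $t$, or $H$.

The first lemma shows that a coarse approximation of $H$ determines the local moments very accurately.

\begin{Lemma}\label{lem:comp}
Let $H,H'\in\HH^r(L)$ satisfy $\sup|H-H'|\leq\omega\leq\lambda$.
Then, for every $D$ with $\|D\|_{(s)}<\infty$ and every admissible $t$,
$$
|\Lambda_{j,t}(D,H)-\Lambda_{j,t}(D,H')|\leq C\|D\|_{(s)}\,\lambda^m\left(\lambda^{s-1}\omega+\lambda^{r-1}\right).
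$$
\end{Lemma}

We next define the random perturbation.
Fix $\kappa\in(0,1]$, and put $w=2^{-\lceil\kappa j\rceil}$ at level $j$.
Then $w\geq\lambda$ and $\lambda^\kappa/2\leq w\leq\lambda^\kappa$.
Let $\mathcal{Q}_j$ be the set of cubes $Q=q+[0,\lambda]^{d+m}\subset\X\times\E$ with $q\in w\mathbb{Z}^d\times\lambda\mathbb{Z}^m$.
Fix $j_0\geq1$ such that, for $j\geq j_0$, each of these cubes lies in $\X_0\times\E$ or in $\X_1\times\E$.
Fix a $C^\infty$ probability density $b$ with compact support in $(0,1)^{d+m}$.
For summable amplitudes $a_j>0$, define, with $u=(x,e)$,
\begin{equation}\label{xi}
\xi(u)\equiv\sum_{j\geq j_0}a_j\sum_{Q\in\mathcal{Q}_j}\ \sum_{i\leq d,\ i'\leq m}\gamma_{Q,i,i'}\,(\partial_{x_i}\partial_{e_{i'}}b)\!\left(\frac{u-q}{\lambda}\right),
\end{equation}
where the $\gamma_{Q,i,i'}$ are independent and uniform on $[-1,1]$.
Every term integrates to zero in $x$ and in $e$, so it changes none of the marginals.

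The second lemma shows that a fixed false competitor is very unlikely to match all the local moments.

\begin{Lemma}\label{lem:anti}
There are constants $c_0,c_1>0$ with the following property.
Let $H\in\HH^r(L)$ and $\delta\in(0,1]$ satisfy $\delta\leq\delta(H)\leq2L\delta$, and put $\ell=\delta^{1/(r-1)}$.
If $j\geq j_0$ and $w\leq c_0\ell$, there are $N\geq c_1(\ell/\lambda)^m$ admissible points $t_1,\dots,t_N$ such that, for every integrable $D_0$,
$$
P\left(\max_{k\leq N}|\Lambda_{j,t_k}(D_0+\xi,H)|\leq c_1a_j\,\delta\,\lambda^{d+m}(\ell/w)^{d/2}\right)\leq2^{-N}.
$$
\end{Lemma}

We now set
\begin{equation}\label{amp}
a_j=j^{-2}\lambda^{s-(1-\kappa)d},\qquad \beta=s+\frac{\kappa d}{2},\qquad \chi=1+\frac{d}{2(r-1)} .
\end{equation}
Because $s\geq d$, level $j$ of (\ref{xi}) is bounded by $Cj^{-2}$.
Its $C^s$ norm in $e$ is at most $Ca_j\lambda^{-s}$, and it vanishes outside a set of $x$ of measure $(\lambda/w)^d\leq2^d\lambda^{(1-\kappa)d}$.
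Hence its norm $\|\cdot\|_{(s)}$ is also at most $Cj^{-2}$.
The series therefore converges absolutely in both norms, uniformly in the coefficients.

\begin{Proposition}\label{prop}
Let $r>2$, $\kappa\in(0,1]$, and $p>0$ satisfy
\begin{equation}\label{p}
p<\kappa(r-1),\qquad p\chi<r-1-\beta,\qquad
\frac{d+m}{r}\left(p\chi+1+\frac{\kappa d}{2}\right)<m\left(1-\frac{p}{r-1}\right),
\end{equation}
and let $0<\theta<\{\chi+(m+\beta)/p\}^{-1}$.
Let $\xi$ be given by (\ref{xi}) and (\ref{amp}), and let $\|D_0\|_{(s)}<\infty$.
With probability one, $D=D_0+\xi$ has the following property: for every $L$ there is $c_L>0$, depending on $D$, such that
\begin{equation}\label{stab}
\KS_D(H)\geq c_L\,\delta(H)^{1/\theta}\qquad\text{for all }H\in\HH^r(L).
\end{equation}
\end{Proposition}

\subsection{Point identification}

When $r>s+1$, the conditions (\ref{p}) hold for small $\kappa$ and smaller $p$.
This gives our main result.

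\begin{Theorem}\label{thm:id}
There is a set $S\subset\F$ that is shy and is a countable union of nowhere dense sets, such that the following holds.
If the design lies in $\F\setminus S$, then for every $r>s+1$ and every $g\in\G^r$, model (\ref{model}) is point identified in $\G^r$.
\end{Theorem}

For a scalar response, Theorems \ref{thm:non} and \ref{thm:id} cover every case.
Almost every design identifies the model if $r>s+1$, and no design does otherwise.
The same dichotomy holds for a vector response, except that the endpoint $r=s+1$ is left open when $s$ is an integer.

\begin{Remark}
The marginals that define $\F$ are arbitrary, and they may even coincide.
What matters is that the instrument changes the distribution of $X$ in different ways for units with different values of $\epsilon$.
\end{Remark}

\begin{Remark}
The rank similarity model of Chernozhukov and Hansen (2005) implies (\ref{model}), with $\epsilon$ uniform and $g$ equal to the structural quantile function.
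Under our smoothness conditions, Theorem \ref{thm:id} therefore identifies the quantile effects of a continuous treatment in that model from one binary instrument, for almost every design.
\end{Remark}

\subsection{Identification with smoother designs}

Assumption 3 requires only continuity in $x$.
Generic identification does not depend on this weak requirement, nor on the design having finitely many derivatives.
In the next theorem, $\F$ and shyness are defined as before, with $\mathbb{F}$ replaced by the stated space.

\begin{Theorem}\label{thm:smooth}
Each of the following conclusions holds outside a set of designs that is shy, is a countable union of nowhere dense sets, and does not depend on $g$.

(i) Let $\mathbb{F}=C^s(\X_0\times\E)\times C^s(\X_1\times\E)$, and let
$$
r>\max\left\{s+1+\frac d2,\ \frac{(d+2)(d+m)}{2m}\right\}.
$$
Then the model is point identified in $\G^r$ for every $g\in\G^r$.

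(ii) Let $\mathbb{F}=C^\infty(\X_0\times\E)\times C^\infty(\X_1\times\E)$.
If $g\in\G^r$ and $\tilde g\in\G^r_I$ are real-analytic in a neighborhood of $\X\times\E$, then they have the same counterfactual maps.
\end{Theorem}

For $d=m=1$ and integers $r$ and $s\geq2$, part (i) and Theorem \ref{thm:non} again give an exact answer: identification is generic if $r\geq s+2$ and impossible otherwise.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimating the counterfactual maps}

Because identification rests on fine features of the design, one might expect only logarithmic rates of convergence.
Inequality (\ref{stab}) gives polynomial rates.
Fix $\bar x\in\X$, and let $R(x,y)\equiv T_{\bar x,x}(y)$.

\begin{Assumption}
(i) The observations $(Y_i,X_i,Z_i)$, $i\leq n$, are i.i.d.
(ii) We have $g(x,\E)=\E$ for all $x$.
(iii) For a known $L$, the map $R$ belongs to $\mathcal{R}\equiv\{\tilde R\in\HH^r(L):\tilde R(\bar x,y)=y\text{ for all }y\}$.
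\end{Assumption}

Condition (ii) says that the support of $Y$ is a known rectangle that does not vary with $x$.
Each $\tilde R\in\mathcal{R}$ defines counterfactual maps $\tilde T_{x',x}(y)=\tilde R^{-1}(x',\tilde R(x,y))$.
We measure its error uniformly, over both counterfactuals and marginal effects:
$$
\mathrm{err}(\tilde R)\equiv\sup_{x,x',y}\left\{|\tilde T_{x',x}(y)-T_{x',x}(y)|+|\partial_{x'}\tilde T_{x',x}(y)-\partial_{x'}T_{x',x}(y)|\right\}.
$$

Let $n_z$ be the size of group $z$.
Let $\widehat{\KS}(\tilde R)$ be the supremum distance between the empirical distribution functions of $\tilde R(X_i,Y_i)$ in the two groups.
This statistic takes finitely many values, so it has a minimizer $\hat R$ over $\mathcal{R}$.
Thus $\hat R$ is a nonparametric version of the minimum distance from independence estimators of Manski (1983) and Torgovitsky (2017).

By Kiefer (1961), there is a constant $k_\alpha$, depending only on $m$ and $\alpha$, with the following property.
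The empirical distribution function of any $n'$ i.i.d.\ vectors in $\R^m$ is uniformly within $k_\alpha/\sqrt{n'}$ of the true one with probability at least $1-\alpha/2$.
Define
$$
\mathcal{C}_n\equiv\left\{\tilde R\in\mathcal{R}:\ \widehat{\KS}(\tilde R)\leq k_\alpha\left(n_0^{-1/2}+n_1^{-1/2}\right)\right\},
$$
with $\mathcal{C}_n=\mathcal{R}$ and $\hat R$ arbitrary if a group is empty.

\begin{Theorem}\label{thm:est}
Suppose that Assumptions 1--4 hold.

(i) For every design and every $n$, $P(R\in\mathcal{C}_n)\geq1-\alpha$.

(ii) If $r>\max\{s+1,d+m\}$, there is $\theta=\theta(r,s,d,m)>0$ such that, for almost every design,
$$
\sup_{\tilde R\in\mathcal{C}_n\cup\{\hat R\}}\mathrm{err}(\tilde R)=O_p\left(n^{-\theta/2}\right)
$$
in outer probability.
One can take $\theta\geq1-C/r$, where $C$ depends only on $s$, $d$, and $m$.
\end{Theorem}

When $m=1$, the condition in (ii) is simply $r>s+1$.
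The constant in the rate depends on the design, and we do not claim that $\theta$ is optimal for a given $r$.
The minimization is nonconvex, and we do not study its computation.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusions}

We determined when independence from one binary instrument identifies an invertible nonseparable model with continuous endogenous variables.
Identification is impossible if the structural function is assumed to be less than one derivative smoother than the design.
If it is more than one derivative smoother, identification holds for almost every design, with no first stage, no intersection condition, and no shape restriction in the explanatory variables.
For sufficiently smooth structural functions, counterfactuals and marginal effects can then be estimated at a rate arbitrarily close to the parametric one.

\renewcommand{\theequation}{A.\arabic{equation}}
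\setcounter{equation}{0}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Appendix: Proofs}

Besides standard calculus in H\"older spaces, we use the following published results.

\begin{itemize}
\item[(F1)] (Kolmogorov and Tikhomirov, 1959.)
Let $0<\omega<1/2$.
Every subset of a ball in $C^r(\X\times\E)$ has an $\omega$-net in the supremum norm, consisting of its own elements, whose log-cardinality is at most $C\omega^{-(d+m)/r}$.
For functions with uniformly bounded holomorphic extensions to a fixed complex neighborhood of $\X\times\E$, the bound is $C\{\log(1/\omega)\}^{d+m+1}$.

\item[(F2)] (Ball, 1986.)
Hyperplane sections of a unit cube have volume at most $\sqrt2$.
Hence, if the $\gamma_i$ are independent and uniform on $[-1,1]$ and $z\neq0$ is a vector, then $P(|y+\sum_iz_i\gamma_i|\leq|z|/4)\leq1/2$ for every $y\in\R$.

\item[(F3)] (Costabel and McIntosh, 2010, Section 3.)
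Let $B$ be the closed unit ball of $\R^m$, and let $C^a_B$ be the set of $C^a$ functions on $\R^m$ supported in $B$.
Bogovski\u{\i}'s operator $\mathcal{B}$ is a pseudodifferential operator of order $-1$ that preserves support in $B$.
For each noninteger $a>0$, it maps $\{u\in C_B^a:\int u=0\}$ boundedly into $(C_B^{a+1})^m$, and $\dv\mathcal{B}u=u$ on this space.
When $m=1$, $\mathcal{B}u(y)=\int_{-\infty}^yu$, so integer $a$ is allowed as well.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem:red}]
Let $\tilde g\in\G^r$ satisfy $\tilde g(x,\E)=g(x,\E)$ for all $x$.
The map $(x,t)\mapsto(x,\tilde g(x,t))$ is a homeomorphism of $\X\times\E$ onto its image.
Extend it to a $C^r$ map on a neighborhood of $\X\times\E$.
By the inverse function theorem, its inverse agrees near each point of the image with a $C^r$ map.
The same holds for $g$.
Hence the map $H$ in (\ref{H}) belongs to $\HH^r$.
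Conversely, each $H\in\HH^r$ arises in this way from $\tilde g(x,t)=g(x,\psi(x,t))$.

The residual $H(X,\epsilon)$ is independent of $Z$ if and only if $\KS_D(H)=0$.
The counterfactual map of $\tilde g$ sends $g(x,e)$ to
\begin{equation}\label{Ttilde}
g\left(x',\psi(x',H(x,e))\right).
\end{equation}
This equals $g(x',e)$ for all $x,x',e$ if and only if $H(x,e)=H(x',e)$ for all $x,x',e$, that is, if and only if $\delta(H)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}]
Choose $s'\in[r-1,s]$, with $s'$ not an integer if $m\geq2$.
The hypotheses allow this choice.
By Lemma \ref{lem:red}, it suffices to find $H\in\HH^{s'+1}$ with $\delta(H)>0$ and $\KS_D(H)=0$.
If $D=0$ almost everywhere, any smooth $H$ that depends on $x$ will do.
We therefore assume otherwise.

\underline{Step 1.}
There are an interior point $t_0$ of $\E$ and a function $b_1\in C^\infty(\X)$ such that $\int D(x,t_0)b_1(x)\,dx=1$.
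By (\ref{zero}), $b_1$ is not constant.
Choose $b_2\in C^\infty(\X)$ such that $1,b_1,b_2$ are linearly independent.
Let $v_0\neq0$ be a $C^\infty$ vector field supported in $B$, and let $\rho\in(0,1)$ satisfy $t_0+2\rho B\subset\E$.
For $v$ in
$$
\mathcal{V}\equiv\left\{v\in(C_B^{s'+1})^m:\ \|v\|_{C^{s'+1}}\leq c_*\right\},
$$
define
$$
\Phi_v(x,y)\equiv y+b_1(x)v(y)+b_2(x)v_0(y),\qquad \psi(x,t_0+\rho y)\equiv t_0+\rho\,\Phi_v(x,y).
$$
Take $c_*$ and $\|v_0\|_{C^{s'+1}}$ at most one and so small that $\partial_y\Phi_v-I$ has operator norm at most $1/2$.
Then $\psi(x,\cdot)$ is a diffeomorphism of $\E$ that is the identity outside $t_0+\rho B$, and its inverse $H$ belongs to $\HH^{s'+1}$.
By linear independence, $\Phi_v(x,y)$ depends on $x$ whenever $v_0(y)\neq0$.
Thus $\delta(H)>0$ for every $v\in\mathcal{V}$.

The difference between the densities of $H(X,\epsilon)$ in the two groups, evaluated at $t_0+\rho y$, is
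$$
M_v(y)=\int_\X D\left(x,t_0+\rho\,\Phi_v(x,y)\right)\det\partial_y\Phi_v(x,y)\,dx .
$$
It vanishes for $y\notin B$ by (\ref{zero}), and we extend it by zero to $\R^m$.
Its integral is zero.
It remains to find $v\in\mathcal{V}$ with $M_v=0$.

\underline{Step 2.}
In this step and the next, constants may depend on $D,b_1,b_2,s'$, but not on $v,v_0,\rho,c_*$.
Because $s\geq1$,
$$
\|D(x,t_0+\rho\,\cdot)-D(x,t_0)\|_{C^{s'}(2B)}\leq C\rho\,\|D(x,\cdot)\|_{C^s}.
$$
The map $\Phi_v(x,\cdot)$ sends $2B$ to itself and is bounded in $C^{s'+1}(2B)$.
Hence replacing the first factor in $M_v$ by $D(x,t_0)$ changes $M_v$ by at most $C\rho$ in $C^{s'}(2B)$.
Moreover, $\det\partial_y\Phi_v$ differs from $1+b_1\dv v$ by at most $C(c_*^2+\|v_0\|_{C^{s'+1}})$ in the same norm.
By (\ref{zero}) and the choice of $b_1$,
$$
\int D(x,t_0)\{1+b_1(x)\dv v\}\,dx=\dv v .
$$
Therefore $E_v\equiv M_v-\dv v$ belongs to $C_B^{s'}$ and has integral zero, and (F3) gives
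\begin{equation}\label{fix}
\|\mathcal{B}E_v\|_{C^{s'+1}}\leq C\|E_v\|_{C^{s'}}\leq C'\left(c_*^2+\|v_0\|_{C^{s'+1}}+\rho\right).
\end{equation}

\underline{Step 3.}
Take $c_*\leq1/(3C')$, and then take $\|v_0\|_{C^{s'+1}}$ and $\rho$ at most $c_*/(3C')$.
By (\ref{fix}), the map $v\mapsto-\mathcal{B}E_v$ sends $\mathcal{V}$ into itself.
The set $\mathcal{V}$ is convex, and it is compact for uniform convergence of functions and their first derivatives.
If $v_k\to v$ in this sense, then $E_{v_k}\to E_v$ uniformly.
Because the sequence is bounded in $C^{s'}$, it also converges in $C^a$ for $0<a<\min\{1,s'\}$.
By (F3), the map is thus continuous.
Schauder's theorem gives $v\in\mathcal{V}$ with $v=-\mathcal{B}E_v$.
Taking the divergence yields $M_v=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:comp}]
Write $\phi(y)=\varphi((y-t)/(A\lambda))$.
Fix $x$ with $K_x\equiv\|D(x,\cdot)\|_{C^s}<\infty$, and suppress $x$ from the notation.
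Let $e_*=\psi(t)$.
Let $\Pi$ be the Taylor polynomial of $D$ at $e_*$ whose order is the largest integer less than $s$.
Its coefficients are bounded by $CK_x$.

\underline{Step 1.}
If $\phi(H(e))\neq0$ or $\phi(H'(e))\neq0$, then $|H(e)-t|\leq A\lambda+\omega$.
Since $\psi$ is Lipschitz, this implies $|e-e_*|\leq C\lambda$.
On this set, $|D-\Pi|\leq CK_x\lambda^s$ and $|\phi(H)-\phi(H')|\leq C\omega/\lambda$.
Thus
\begin{equation}\label{rough}
\left|\int_\E(D-\Pi)\{\phi(H)-\phi(H')\}\,de\right|\leq CK_x\lambda^{m+s-1}\omega .
\end{equation}

\underline{Step 2.}
The Jacobian determinant of $\psi$ has constant sign, so
$$
\int_\E\Pi(e)\phi(H(e))\,de=\pm\int\Pi(\psi(y))\det\partial\psi(y)\,\phi(y)\,dy .
$$
Let $\Psi$ be the Taylor polynomial of $\psi$ at $t$ whose order is the largest integer less than $r$.
The support of $\phi$ lies in $\E$, and on it $|\psi-\Psi|\leq C\lambda^r$ and $|\partial\psi-\partial\Psi|\leq C\lambda^{r-1}$.
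Hence $\Pi(\psi)\det\partial\psi$ differs there from $\Pi(\Psi)\det\partial\Psi$ by at most $CK_x\lambda^{r-1}$.
The latter function is a polynomial of degree at most $r(s+m)$, so it is orthogonal to $\phi$.
Consequently,
\begin{equation}\label{poly}
\left|\int_\E\Pi(e)\phi(H(e))\,de\right|\leq CK_x\lambda^{m+r-1}.
\end{equation}
This step used only the degree of $\Pi$ and the bound on its coefficients.
Hence (\ref{poly}) also holds with $H'$ in place of $H$.
Adding these two bounds to (\ref{rough}) and integrating over $x$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:anti}]
\underline{Step 1.}
We locate a region in which $H$ depends on $x$.
Choose $i$ and $u_0=(x_0,e_0)$ such that $v\equiv\partial_{x_i}H$ satisfies $|v(u_0)|\geq\delta$.
We have $\sup|v|\leq2L\delta$ and $\|v\|_{C^{r-1}}\leq L$.
The interpolation inequality for H\"older norms gives
\begin{equation}\label{interp}
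\sup|\nabla v|\leq C\delta^{1-1/(r-1)}=C\delta/\ell .
\end{equation}
Hence, for some constant $c_2>0$, we have $|v|\geq\delta/2$ within distance $c_2\ell$ of $u_0$.
Since $\psi$ is Lipschitz, there are cubes $U\subset\X$ and $V\subset\E$ of side $c\ell$, containing $x_0$ and $H(u_0)$, such that $(x,\psi(x,t))$ is within $c_2\ell/2$ of $u_0$ for all $(x,t)\in U\times V$.

Recall that $\lambda\leq w\leq c_0\ell$.
For small $c_0$, the cube $V$ contains $N\geq c(\ell/\lambda)^m$ disjoint balls of radius $A\lambda$.
Let $t_1,\dots,t_N$ be their centers.
Similarly, $U$ contains at least $c(\ell/w)^d$ cubes $x+[0,\lambda]^d$ with $x\in w\mathbb{Z}^d$.
For each $k$ and each such $x$, choose a cube of $\mathcal{Q}_j$ that lies over $x+[0,\lambda]^d$ and contains $(x,\psi(x,t_k))$.
Let $\mathcal{Q}_{j,k}$ be the set of cubes chosen for $k$.
For small $c_0$, we have $|v|\geq\delta/2$ on all of them.

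By the choice of $A$, we have $|H-t_k|\leq A\lambda/2$ on each $Q\in\mathcal{Q}_{j,k}$.
The sets $\mathcal{Q}_{j,k}$ are therefore disjoint.
On $Q\in\mathcal{Q}_{j,k}$, the function $\varphi((H-t_{k'})/(A\lambda))$ vanishes for $k'\neq k$, and it equals $|H-t_k|^2/(2A^2\lambda^2)$ for $k'=k$.

\underline{Step 2.}
For $Q\in\mathcal{Q}_{j,k}$ with corner $q$, let $a_jz_{Q,i'}$ be the coefficient of $\gamma_{Q,i,i'}$ in $\Lambda_{j,t_k}(\xi,H)$.
Integrating by parts twice gives
\begin{align*}
z_{Q,i'}&=\int_Q(\partial_{x_i}\partial_{e_{i'}}b)\!\left(\frac{u-q}{\lambda}\right)\frac{|H(u)-t_k|^2}{2A^2\lambda^2}\,du\\
&=A^{-2}\int_Q b\!\left(\frac{u-q}{\lambda}\right)\left\{\partial_{e_{i'}}H\cdot v+(H-t_k)\cdot\partial_{e_{i'}}v\right\}du .
\end{align*}
On $Q$, the matrix $\partial_eH$ varies by at most $C\lambda$.
By (\ref{interp}) and $\ell\leq1$, the expression in braces is therefore within $C\lambda\delta/\ell$ of $\partial_{e_{i'}}H(q)\cdot v(q)$.
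The inverse of $\partial_eH$ is bounded, so $|\partial_eH(q)^{\top}v(q)|\geq c\delta$.
Since $\lambda/\ell\leq c_0$, for small $c_0$ we obtain
$$
\Big(\sum_{i'}z_{Q,i'}^2\Big)^{1/2}\geq c\,\delta\lambda^{d+m}.
$$
Thus the vector $(a_jz_{Q,i'})$, indexed by $Q\in\mathcal{Q}_{j,k}$ and $i'\leq m$, has length at least $c\,a_j\delta\lambda^{d+m}(\ell/w)^{d/2}$.

\underline{Step 3.}
Condition on all coefficients in (\ref{xi}) except the $\gamma_{Q,i,i'}$ with $Q\in\bigcup_k\mathcal{Q}_{j,k}$ and $i'\leq m$, where $i$ is the index chosen in Step 1.
By Step 1, the moments $\Lambda_{j,t_k}(D_0+\xi,H)$, $k\leq N$, are affine functions of disjoint sets of the remaining coefficients.
They are therefore conditionally independent.
By Step 2 and (F2), for small $c_1$ each of them satisfies the bound in the lemma with conditional probability at most $1/2$.
Multiplying these probabilities completes the proof.
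\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
It suffices to treat each integer $L$ separately.
The norm $\|D\|_{(s)}$ is bounded by a nonrandom constant.
For $\nu\geq1$, put $\delta=2^{-\nu}$ and
$$
\HH_\nu\equiv\{H\in\HH^r(L):\ L\delta<\delta(H)\leq2L\delta\}.
$$
These sets cover all $H\in\HH^r(L)$ with $\delta(H)>0$.

\underline{Step 1.}
Consider a level $j$ and an index $\nu\leq pj$, so that $\delta\geq\lambda^p$ and $\ell\geq\lambda^{p/(r-1)}$.
All limits below are as $j\to\infty$, uniformly in such $\nu$.
The first inequality in (\ref{p}) gives $w/\ell\to0$.
Hence, for large $j$, Lemma \ref{lem:anti} applies to every element of $\HH_\nu$, with
$$
N\geq N_j\equiv c_1\lambda^{-m\{1-p/(r-1)\}} .
$$
By (\ref{amp}) and $w\leq\lambda^\kappa$, the threshold in that lemma is at least
$$
\sigma\equiv c_1j^{-2}\delta^\chi\lambda^{m+\beta}.
$$
Put $\omega\equiv j^{-3}\delta^\chi\lambda^{1+\kappa d/2}\leq\lambda$, and fix a nonrandom $\omega$-net of $\HH_\nu$ as in (F1).
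Its log-cardinality is at most
$$
C\left(j^{3}\lambda^{-(p\chi+1+\kappa d/2)}\right)^{(d+m)/r}=o(N_j),
$$
by the third inequality in (\ref{p}).

Call level $j$ \emph{good} if, for every $\nu\leq pj$ and every $H'$ in the corresponding net, some admissible $t$ satisfies $|\Lambda_{j,t}(D,H')|>\sigma$.
By Lemma \ref{lem:anti} and a union bound, a large level $j$ fails to be good with probability at most $pj\,2^{-N_j/2}$.
These probabilities are summable, because $N_j$ grows geometrically.
By the Borel--Cantelli lemma, almost surely all large levels are good.

\underline{Step 2.}
Let $j$ be good, let $\nu\leq pj$, and let $H\in\HH_\nu$.
Choose $H'$ in the net with $\sup|H-H'|\leq\omega$, and choose $t$ as above.
By Lemma \ref{lem:comp},
$$
\frac{|\Lambda_{j,t}(D,H)-\Lambda_{j,t}(D,H')|}{\sigma}\leq C\|D\|_{(s)}\left(j^{-1}+j^2\lambda^{r-1-\beta-p\chi}\right).
$$
The right side tends to zero by the second inequality in (\ref{p}).
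Hence $|\Lambda_{j,t}(D,H)|\geq\sigma/2$ for large $j$.
By (\ref{KS}), there is almost surely a finite $J$ such that
$$
\KS_D(H)\geq c\,j^{-2}\,2^{-\nu\chi}\,2^{-j(m+\beta)}\qquad\text{for all }j\geq J,\ \nu\leq pj,\ H\in\HH_\nu .
$$
For any $\nu\geq1$, take $j=\max\{J,\lceil\nu/p\rceil\}$.
This gives $\KS_D(H)\geq c'\nu^{-2}2^{-\nu\{\chi+(m+\beta)/p\}}$ on $\HH_\nu$, where $c'>0$ depends on $J$ but not on $\nu$.
Since $1/\theta>\chi+(m+\beta)/p$ and $\delta(H)\leq2L\cdot2^{-\nu}$, inequality (\ref{stab}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:id}]
Fix $r>s+1$.
Then $r>d+1\geq\max\{2,(d+m)/m\}$.
Choose $\kappa$ so small that $r-1>\beta$ and $(d+m)(1+\kappa d/2)<mr$.
Then (\ref{p}) holds for all small $p>0$.

Let $\xi_1$ be the sum of the terms of (\ref{xi}) whose cubes lie in $\X_1\times\E$, and let $-\xi_0$ be the sum of the other terms.
By the bounds following (\ref{amp}), the series for $(\xi_0,\xi_1)$ converges in $\mathbb{F}_0$, uniformly in the coefficients.
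Thus $(\xi_0,\xi_1)$ is a continuous function on the compact space $[-1,1]^{\mathbb{N}}$, and its distribution has compact support.
Adding $(\xi_0,\xi_1)$ to $f$ adds $\xi$ to $f_1-f_0$.

For each integer $L\geq1$, define
$$
S_{r,L}\equiv\left\{f\in\mathbb{F}:\ \KS_{f_1-f_0}(H)=0\text{ for some }H\in\HH^r(L)\text{ with }\delta(H)\geq1/L\right\}.
$$
By the Arzel\`a--Ascoli theorem, the set of these $H$ is compact for uniform convergence of maps and their first derivatives.
The equation $\KS_D(H)=0$ means that $\iint D\,\phi(H)=0$ for every continuous $\phi$, and each of these integrals is jointly continuous in $(D,H)$.
Hence $S_{r,L}$ is closed.
By Proposition \ref{prop}, $P(f+(\xi_0,\xi_1)\in S_{r,L})=0$ for every $f\in\mathbb{F}$.
Thus $S_{r,L}\cap\F$ is shy.
Being closed in $\F$ with empty interior, it is also nowhere dense.

Let $S$ be the union of these sets over integers $L$ and rational $r>s+1$.
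The classes $\HH^r$ decrease as $r$ increases, so Lemma \ref{lem:red} gives the conclusion for every real $r>s+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
(i) Take $\kappa=1$.
Then $a_j=j^{-2}\lambda^s$, so the series for $\xi_0$ and $\xi_1$ converge in $C^s(\X\times\E)$, uniformly in the coefficients.
The hypothesis on $r$ says that $r-1>\beta$ and $(d+m)(1+d/2)<mr$.
Hence (\ref{p}) holds for small $p$.
The remaining argument is the proof of Theorem \ref{thm:id} for this value of $r$.

(ii) Take $\kappa=1$ and $a_j=\exp(-j^2)$.
The series for $\xi_0$ and $\xi_1$ now converge in every $C^a$ norm, uniformly in the coefficients.
If $g$ and $\tilde g$ are real-analytic, so is the map $H$ in (\ref{H}).
If also $\delta(H)>0$, then $H$ belongs, for some integers $L,\nu\geq1$, to the following set $\mathcal{A}_{L,\nu}$.
It consists of the $H\in\HH^3(L)$ with $2^{-\nu}\leq\delta(H)\leq2L\cdot2^{-\nu}$ that have a holomorphic extension, bounded by $L$, to the open complex $1/L$-neighborhood of $\X\times\E$.
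By Montel's theorem, $\mathcal{A}_{L,\nu}$ is compact.
As before, the $f$ for which $\KS_{f_1-f_0}$ vanishes somewhere on $\mathcal{A}_{L,\nu}$ therefore form a closed set.
It suffices to show that this set is shy.

Fix $f\in\mathbb{F}$ and let $D=f_1-f_0+\xi$.
For large $j$, Lemma \ref{lem:anti}, with $r=3$, applies to every element of $\mathcal{A}_{L,\nu}$.
It gives $N\geq c\,2^{jm}$ points, where $c$ may now depend on $\nu$, and a threshold of at least $\exp(-2j^2)$.
Take an $\omega$-net of $\mathcal{A}_{L,\nu}$ with $\omega=\exp(-3j^2)$.
By (F1), its log-cardinality is $O(j^{2(d+m+1)})$.

Suppose that $\KS_D(H)=0$ for some $H\in\mathcal{A}_{L,\nu}$.
By (\ref{KS}), all local moments of $H$ vanish.
Since $\varphi$ is Lipschitz and $D$ has a nonrandom bound, the nearest element $H'$ of the net satisfies
$$
|\Lambda_{j,t}(D,H')|\leq C\omega/\lambda\leq\exp(-2j^2)
$$
for large $j$ and all admissible $t$.
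By Lemma \ref{lem:anti}, the probability that such an $H'$ exists is at most $\exp\{O(j^{2(d+m+1)})\}\,2^{-c2^{jm}}$.
This tends to zero as $j\to\infty$, so the event has probability zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
(i) We have $R(X_i,Y_i)=g(\bar x,\epsilon_i)$.
Given the $Z_i$, these vectors are i.i.d., with the same distribution in both groups.
Apply the definition of $k_\alpha$ to each group and use the triangle inequality.

(ii) \underline{Step 1.}
Choose $\kappa$ and $p$ satisfying (\ref{p}), as in the proof of Theorem \ref{thm:id}, and choose $\theta$ as in Proposition \ref{prop}.
For fixed $L$ and $c_L$, inequality (\ref{stab}) defines a closed subset of $\mathbb{F}$.
The set on which the conclusion of Proposition \ref{prop} fails is therefore Borel, and the proposition shows that it is shy.
Fix a design outside this set.

\underline{Step 2.}
For $\tilde R\in\mathcal{R}$, put $H(x,e)=\tilde R(x,g(x,e))$.
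These maps lie in $\HH^r(L')$, where $L'$ depends only on $L$ and $g$.
Consider the class of functions $1\{H(x,e)\leq t\}$ with $H\in\HH^r(L')$ and $t\in\E$.
Approximate $H$ by an element $H'$ of an $\omega$-net, and $t$ by a point $t'$ of a grid of mesh $\omega$.
With $\mathbf{1}=(1,\dots,1)$,
$$
1\{H'\leq t'-2\omega\mathbf{1}\}\leq1\{H\leq t\}\leq1\{H'\leq t'+2\omega\mathbf{1}\}.
$$
The density of $H'(X,\epsilon)$ in each group is bounded uniformly in $H'$, so this bracket has $L^2$ size $O(\omega^{1/2})$.
By (F1), the bracketing entropy at $L^2$ size $\varepsilon$ is $O(\varepsilon^{-2(d+m)/r})$.
Its square root is integrable at zero because $r>d+m$.
A class with this property is Donsker (van der Vaart, 1998, Theorem 19.5).
Hence
$$
\sup_{\tilde R\in\mathcal{R}}|\widehat{\KS}(\tilde R)-\KS_D(H)|=O_p(n^{-1/2}).
$$
In particular, $\widehat{\KS}(\hat R)\leq\widehat{\KS}(R)=O_p(n^{-1/2})$.
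It follows that $\KS_D(H)=O_p(n^{-1/2})$ uniformly over $\mathcal{C}_n\cup\{\hat R\}$.
By (\ref{stab}), $\delta(H)=O_p(n^{-\theta/2})$ uniformly over the same set.

\underline{Step 3.}
By (\ref{Ttilde}), $\tilde T_{x',x}(g(x,e))=g(x',e')$, where $e'=\psi(x',H(x,e))$.
Since $e=\psi(x',H(x',e))$, we have $|e'-e|\leq C\delta(H)$.
Differentiating $H(x,\psi(x,t))=t$ gives $|\partial_x\psi|\leq C\delta(H)$, and hence $|\partial_{x'}e'|\leq C\delta(H)$.
Because $g$ has bounded second derivatives, $\mathrm{err}(\tilde R)\leq C\delta(H)$, with $C$ depending on $g$ and $L$.
This proves the rate.

\underline{Step 4.}
For large $r$, take $\kappa=1$ and $p=r/(2d+4)$.
The first two inequalities in (\ref{p}) then hold.
As $r\to\infty$, the two sides of the third converge to $(d+m)/(2d+4)$ and $m(2d+3)/(2d+4)$, so it holds as well.
For this choice, $\chi+(m+\beta)/p=1+O(1/r)$.
Thus we can take $\theta\geq1-C/r$ for large $r$.
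For the remaining $r$, the same inequality is trivial once $C$ is enlarged.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}\small

\item Anderes, E., and S. Chatterjee (2009): ``Consistent estimates of deformed isotropic Gaussian random fields on the plane,'' \emph{Annals of Statistics}, 37.

\item Andrews, D. W. K. (2017): ``Examples of $L^2$-complete and boundedly-complete distributions,'' \emph{Journal of Econometrics}, 199.

\item Ball, K. (1986): ``Cube slicing in $\R^n$,'' \emph{Proceedings of the American Mathematical Society}, 97.

\item Caetano, C., and J. C. Escanciano (2021): ``Identifying multiple marginal effects with a single instrument,'' \emph{Econometric Theory}, 37.

\item Centorrino, S., F. F\`eve, and J.-P. Florens (2025): ``Iterative estimation of nonparametric regressions with continuous endogenous variables and discrete instruments,'' \emph{Journal of Econometrics}; arXiv:1905.07812.

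\item Chen, X., V. Chernozhukov, S. Lee, and W. K. Newey (2014): ``Local identification of nonparametric and semiparametric models,'' \emph{Econometrica}, 82.

\item Chernozhukov, V., I. Fern\'andez-Val, S. Han, and K. W\"uthrich (2024): ``Estimating causal effects of discrete and continuous treatments with binary instruments,'' arXiv:2403.05850.

\item Chernozhukov, V., and C. Hansen (2005): ``An IV model of quantile treatment effects,'' \emph{Econometrica}, 73.

\item Chernozhukov, V., G. W. Imbens, and W. K. Newey (2007): ``Instrumental variable estimation of nonseparable models,'' \emph{Journal of Econometrics}, 139.

\item Costabel, M., and A. McIntosh (2010): ``On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains,'' \emph{Mathematische Zeitschrift}, 265.

\item Dacorogna, B., and J. Moser (1990): ``On a partial differential equation involving the Jacobian determinant,'' \emph{Annales de l'Institut Henri Poincar\'e C}, 7.

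\item D'Haultf\oe uille, X., and P. F\'evrier (2015): ``Identification of nonseparable triangular models with discrete instruments,'' \emph{Econometrica}, 83.

\item Dunker, F., J.-P. Florens, T. Hohage, J. Johannes, and E. Mammen (2014): ``Iterative estimation of solutions to noisy nonlinear operator equations in nonparametric instrumental regression,'' \emph{Journal of Econometrics}, 178.

\item Galeati, L., and M. Gubinelli (2020): ``Noiseless regularisation by noise,'' arXiv:2003.14264.

\item Gunsilius, F. (2023): ``A condition for the identification of multivariate models with binary instruments,'' \emph{Journal of Econometrics}, 235; with corrigendum and addendum, arXiv:2607.01429.

\item Holovchak, A., S. Saengkyongam, N. Meinshausen, and X. Shen (2025): ``Distributional instrumental variable method,'' arXiv:2502.07641.

\item Hunt, B. R., and V. Y. Kaloshin (1999): ``Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces,'' \emph{Nonlinearity}, 12.

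\item Hunt, B. R., T. Sauer, and J. A. Yorke (1992): ``Prevalence: a translation-invariant `almost every' on infinite-dimensional spaces,'' \emph{Bulletin of the American Mathematical Society}, 27.

\item Ishihara, T. (2021): ``Partial identification of nonseparable models using binary instruments,'' \emph{Econometric Theory}, 37; arXiv:1707.04405.

\item Kasy, M. (2011): ``Identification in triangular systems using control functions,'' \emph{Econometric Theory}, 27.

\item Kiefer, J. (1961): ``On large deviations of the empiric d.f.\ of vector chance variables and a law of the iterated logarithm,'' \emph{Pacific Journal of Mathematics}, 11.

\item Kolmogorov, A. N., and V. M. Tikhomirov (1959): ``$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces,'' \emph{Uspekhi Matematicheskikh Nauk}, 14.

\item Loh, I. (2019): ``Nonparametric identification and estimation with independent, discrete instruments,'' arXiv:1906.05231.

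\item Manski, C. F. (1983): ``Closest empirical distribution estimation,'' \emph{Econometrica}, 51.

\item Torgovitsky, A. (2015): ``Identification of nonseparable models using instruments with small support,'' \emph{Econometrica}, 83.

\item Torgovitsky, A. (2017): ``Minimum distance from independence estimation of nonseparable instrumental variables models,'' \emph{Journal of Econometrics}, 199.

\item van der Vaart, A. W. (1998): \emph{Asymptotic Statistics}, Cambridge University Press.
\end{list}

\end{document}
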